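# The Sakellaridis–Venkatesh conjecture for split symmetric varieties over local function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X=H\backslash G$ be a symmetric variety over $\mathbb F_q$, with $q$ odd, $G$ and $H$ split and connected, and let $F=\mathbb F_q((\varpi))$. We prove that the Genestier–Lafforgue parameter of every representation in the support of $L^2(X(F))$ comes from an Arthur parameter that factors through $\check G_X\times SL_2$. This is the Sakellaridis–Venkatesh support conjecture for these varieties, at the level of parameters. We deduce that the parameter of every distinguished representation factors through $\check G_X\times SL_2$.

## 1. Introduction

Let $G$ be a split reductive group over a non-archimedean local field $F$, and let $X$ be a homogeneous spherical $G$-variety. Sakellaridis–Venkatesh [SV] and Knop–Schalke [KS] attach to $X$ a dual group, whose image in $\check G$ we call $\check G_X$, and a commuting homomorphism $\iota_X:SL_2\to\check G$.

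Conjecture 1.3.1 of [SV] says that $L^2(X(F))$ is supported on the Arthur packets of the parameters $\psi\times\iota_X$. Here $\psi:W_F\times SL_2(\mathbb C)\to\check G_X$ is *tempered*, meaning continuous, bounded on $W_F$ and algebraic on $SL_2$. For $y\in W_F$ put
$$\|y\|=q^{\deg y},\qquad j(y)=\mathrm{diag}(\|y\|^{1/2},\|y\|^{-1/2}).$$
Every member of such a packet should have semisimple parameter $\psi(y,j(y))\,\iota_X(j(y))$. Arthur packets have not been constructed for general $G$, but the semisimple parameter $\varphi_\pi$ of an irreducible representation $\pi$ has. In positive characteristic it is due to Genestier–Lafforgue [GL], and it agrees with the Fargues–Scholze parameter [LH].

### Previous results

The following are known in characteristic zero.

- Sakellaridis [Sa] treated the unramified spectrum.
- For large classes of varieties, [SV] and Delorme [Dm] reduce the Plancherel formula to discrete spectra, whose parameters they leave undetermined.
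- Assuming Arthur's global conjectures, [SV, §16] studies the $SL_2$-type by globalization.
- Gan–Gomez [GG] proved the conjecture for many varieties of low rank.
- Beuzart-Plessis [BP] treated $GL_n(F)\backslash GL_n(E)$ and Hermitian matrices. Lapid–Offen [LO] treated $Sp_{2n}\backslash GL_{2n}$. Moeglin–Renard [MR] treated discrete series of real classical symmetric spaces.

For arbitrary distinguished representations, factorization through $\check G_X\times SL_2$ is stated as a conjecture by Takeda [Tk]. In 2026 Takaya–Lin [TL] predicted such a factorization for Fargues–Scholze parameters of Langlands–Shahidi type, on the basis of a categorical conjecture. I know of no earlier proof of either statement for general split symmetric varieties over any non-archimedean field.

### New results

From now on $F=\mathbb F_q((\varpi))$, the groups $H\subset G$ are split connected reductive over $\mathbb F_q$, and $X=H\backslash G$. Equalities of parameters are up to $\check G$-conjugacy.

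**Theorem A.** *Suppose $q$ is odd and $H=(G^\theta)^0$ for an involution $\theta$ of $G$. Let $\pi$ be an irreducible smooth representation of $G(F)$.*

1. *If $\pi$ is in the support of $L^2(X(F))$, there is a tempered $\psi:W_F\times SL_2(\mathbb C)\to\check G_X$ with*
$$\varphi_\pi(y)=\psi(y,j(y))\,\iota_X(j(y)).$$
2. *If $\pi$ embeds in $C^\infty(X(F))$, for instance if $\mathrm{Hom}_{H(F)}(\pi,\mathbb C)\ne0$, there is a homomorphism $\varphi:W_F\to\check G_X$ with $\varphi_\pi(y)=\varphi(y)\,\iota_X(j(y))$.*

There is no restriction on the type or rank of $G$, or on the depth of $\pi$. For example, for the pairs $(E_6,A_5A_1)$, $(E_7,D_6A_1)$ and $(E_8,E_7A_1)$, all distinguished representations have parameters factoring through $F_4\times SL_2$.

Theorem A follows from a result about arbitrary pairs $H\subset G$, spherical or not, for any $q$. Fix split maximal tori $T_H\subset T$ and positive roots for both groups, with half-sums $\rho_H$ and $\rho$. Let $W$ be the Weyl group of $G$. For an $H$-dominant $\mu\in X_*(T_H)$, let $\mu^+$ be its $G$-dominant conjugate and put
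$$\delta(\mu)=\langle\mu,2\rho_H\rangle-\langle\mu^+,\rho\rangle .$$
Call $\nu\in X^*(T)_{\mathbb R}$ a *majorant* if it is dominant, $-\nu\in W\nu$, and $\delta(\mu)\le\langle\mu^+,\nu\rangle$ for all such $\mu$. Proposition 5 shows that there is a least majorant $\nu$, meaning one that minimizes $\langle\lambda,\nu\rangle$ for every dominant $\lambda\in X_*(T)$. Put
$$\check M=Z_{\check G}(\nu),\qquad \kappa=2\sum_{\langle\check\alpha,\nu\rangle>0}\check\alpha,\qquad m(\lambda)=\#\{\mu:\ \mu^+=\lambda,\ \delta(\mu)=\langle\lambda,\nu\rangle\}.$$
Then $\kappa$ is a character of $\check M$, and any $\check M$-dominant weight becomes dominant after adding a multiple of $\kappa$. Write $V_\lambda$ and $V^M_\lambda$ for the irreducible representations of $\check G$ and $\check M$ of highest weight $\lambda$, and $\chi_\lambda,\chi_\lambda^M$ for their characters.

**Theorem B.** *Let $\pi$ be in the support of $L^2(X(F))$. There are a compact subgroup $S\subset\check M$ and a tempered $\psi$ with $\psi(W_F\times SU_2)\subset S$ such that*
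$$\varphi_\pi(y)=\psi(y,j(y))\,\|y\|^\nu,\qquad \kappa|_S=1,\qquad \dim (V^M_\lambda)^S=m(\lambda)\ \text{ for all dominant }\lambda .$$

These results concern equal characteristic only, whereas [SV] works in characteristic zero. They determine parameters. They do not construct Arthur packets or compute multiplicities.

### Method

The starting point is the idea of Ciubotaru–Harris [CH]. By Deligne's theory of weights, V. Lafforgue's parameter of an automorphic representation has the same weights at every unramified place, and these govern the weights at ramified places. So information about unitary spherical representations at one place can be carried to all the others. Their results on the Ramanujan–Arthur conjecture have since been extended [OA]; we do not use the extension.

We apply this idea to automorphic representations that approximate $L^2(X)$, as in the Burger–Li–Sarnak method [BLS] and Clozel's use of it [Cl]. This gives $\nu$. The new step is to carry over the whole monodromy group as well. We control Satake parameters at places of degree $d$ using a level of degree $d^4$. The Riemann hypothesis then lets these places detect the monodromy group, with error $O(d^4q^{-d/2})$. Recognizing a group from dimensions of invariants is an idea of Larsen–Pink [LP].

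## 2. Results used

Fix $\ell\nmid q$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. Weights refer to this isomorphism. Fix a compact form $\check G_c$ containing the maximal compact subgroup $\check T_c$ of $\check T$, and put $\check M_c=\check M\cap\check G_c$.

**(R1) Local parameters** [GL]. The map $\pi\mapsto\varphi_\pi$ is compatible with normalized parabolic induction, character twists and the Satake isomorphism. So it factors through the Bernstein variety. On each component of that variety, the restriction of $\varphi_\pi$ to the inertia group $I_F$ has finite image and is constant up to conjugacy. Conjugation-invariant regular functions of $(\varphi_\pi(y_1),\dots,\varphi_\pi(y_n))$ are regular on the component.

**(R2) Depth zero.** If $\pi$ has depth zero, then $\varphi_\pi$ is tamely ramified. Dat–Lanard [DL, §1.1] deduce this for Fargues–Scholze parameters from independence of $\ell$, which is proved in [Sc]. By [LH] it holds for $\varphi_\pi$.

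**(R3) Global parameters.** Let $K$ be a global function field. The space $L^2(G(K)\backslash G(\mathbb A))$ is a direct integral of irreducible representations $\Pi$, each a subquotient of a representation induced from a cuspidal representation of a Levi subgroup [MW]. Apply [VL] and the local-global compatibility of [GL] to an unramified twist of that cuspidal representation. This gives a continuous $\sigma:W_K\to\check G(\overline{\mathbb Q}_\ell)$ whose image has reductive Zariski closure. It is unramified wherever $\Pi$ is, and its restriction at any place $v$ has semisimplification $\varphi_{\Pi_v}$.

**(R4) Weights.** An irreducible lisse Weil sheaf on a curve over $\mathbb F_q$ is pure of some real weight [LL, VII.6–VII.8]. If a lisse sheaf is pure of weight $0$, then its $H^1_c$ has weights $\le1$. Moreover, at each puncture the $i$-th graded piece of its monodromy filtration has weight $i$ [De, §3.3 and 1.8.4].

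**(R5) The Lusztig–Kato formula** (see [Gr]). Over a local field with $Q$ residue elements, let $h_\lambda$ be the spherical Hecke function with Satake transform $\chi_\lambda$. For dominant $\mu$,
$$h_\lambda(\varpi^\mu)=Q^{-\langle\mu,\rho\rangle}\,\mathsf K_{\lambda\mu}(Q^{-1}).$$
Here $\mathsf K_{\lambda\lambda}=1$, $\mathsf K_{\lambda\mu}\in t\,\mathbb Z_{\ge0}[t]$ for $\mu<\lambda$, and $\mathsf K_{\lambda\mu}=0$ otherwise. In particular $h_\lambda\ge0$.

**(R6) Invariant theory.** A tuple in a complex reductive group has closed conjugation orbit if and only if it generates a subgroup with reductive Zariski closure [Ri]. For reductive $R\subset\check G$, the map $R^n/\!/R\to\check G^n/\!/\check G$ is finite [Vi].

**(R7) Losev's theorem** [Lo]. A smooth affine spherical variety is determined by its weight monoid. Hence two reductive subgroups $R,R'\subset\check M$ are conjugate if $\dim V^R=\dim V^{R'}\le1$ for every irreducible representation $V$ of $\check M$.

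We also need a compactness lemma.

**Lemma 1.**

(a) *Every sequence of closed subgroups of $\check M_c$ has a subsequence converging in the Hausdorff metric to a closed subgroup $S$. Along it, the Haar probability measures converge to that of $S$.*

(b) *Let $b_n\to b$ in the Bernstein variety and $\xi_n\to\nu$. Suppose $\varphi_{b_n}(y)=\psi_n(y,j(y))\|y\|^{\xi_n}$, with $\psi_n$ tempered and $\psi_n(W_F\times SU_2)\subset\check M_c$. Then a subsequence of $\psi_n$ converges to a tempered $\psi$, and $\varphi_b(y)=\psi(y,j(y))\|y\|^\nu$.*

*Proof.* (a) The space of closed subgroups is compact. Any weak limit of the Haar measures is supported on $S$ and invariant under $S$.

(b) By (R1), the $\psi_n$ are trivial on a fixed open subgroup of $I_F$. Homomorphisms from the product of a fixed finite group and $SU_2$ to $\check M_c$ form finitely many conjugacy classes, and the Frobenius images lie in a compact set. So a subsequence converges. The limit $\psi(y,j(y))\|y\|^\nu$ is semisimple, and by (R1) it has the same invariants as $\varphi_b$. Apply (R6). ∎

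## 3. Globalization

Fix a $G(F)$-orbit in $X(F)$. It is open, and $X$ is smooth, so it contains a point $x$ defined over the henselization of $\mathbb F_q(\varpi)$ in $F$. Thus $x\in X(K)$ for a global field $K\subset F$ with a place $u$ such that $K_u=F$. The constant field of $K$ is $\mathbb F_q$, and $\deg u=1$. The stabilizer $H'$ of $x$ is a connected reductive $K$-group.

Call a place $v\ne u$ *good* if $x\in X(\mathfrak o_v)$. Almost all places are good. At a good place $xG(\mathfrak o_v)=X(\mathfrak o_v)$, by Lang's theorem and Hensel's lemma.

Fix a principal congruence subgroup $U_u\subset G(\mathfrak o_u)$. For large $d$, choose a good place $u'$ of degree $d^4$, and let $U_{u'}$ be the first congruence subgroup there. At all other places put $U_v=G(\mathfrak o_v)$, and let $U=\prod U_v$. Let $\Phi_v\in L^2(X(K_v))$ be the characteristic function of $xU_v$, normalized to have norm one.

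Embed $G$ in some $SL_n$ over $\mathbb F_q$. For $g\in G(\mathbb A)$ define
$$\mathrm{ht}(g)=\sum_v\deg v\cdot\max_{i,i'}\bigl(-\mathrm{ord}_v\,g_{v,ii'}\bigr).$$
This function is subadditive and bi-invariant under $\prod G(\mathfrak o_v)$, and $\mathrm{ht}(g^{-1})\le n\,\mathrm{ht}(g)$. If $\mathrm{ht}(g)<\deg v$, then $g_v\in G(\mathfrak o_v)$.

**Proposition 2.** *There are $U$-invariant unit vectors $\Psi_d\in L^2(G(K)\backslash G(\mathbb A))$ with the following property. For each fixed $C$, as $d\to\infty$,*
$$\langle g\Psi_d,\Psi_d\rangle=(1+o(1))\prod_v\langle g_v\Phi_v,\Phi_v\rangle$$
*uniformly for $g$ with $g_{u'}=1$ and $\mathrm{ht}(g)\le Cd$.*

*Proof.* **An almost invariant set.** The absolute values of the $K$-rational characters of $H'$ define a surjection $\deg:H'(\mathbb A)\to\mathbb Z^r$, with $|\deg h|=O(1+\mathrm{ht}\,h)$. Its fibres in $H'(K)\backslash H'(\mathbb A)$ all have the same finite volume (Harder; see [Co]). Let $B_d$ be the preimage of $[-d^2,d^2]^r$ in this quotient. Let $\Omega\subset B_d$ be the compact open set of points that have a representative of height $\le d^3$.

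Each fibre in $B_d$ is a translate of the zero fibre by an element of height $O(d^2)$. The points of height $\le d$ exhaust the zero fibre as $d\to\infty$. Hence $\mathrm{vol}\,\Omega/\mathrm{vol}\,B_d\to1$. An element of height $\le Cd$ shifts degrees by $O(d)$, so
$$\mathrm{vol}(\Omega\cap\Omega h^{-1})/\mathrm{vol}\,\Omega\to1\quad\text{uniformly for }h\in H'(\mathbb A),\ \mathrm{ht}(h)\le Cd. \tag{1}$$

**Injectivity.** Put $Y=\Omega U\subset H'(K)\backslash G(\mathbb A)$. We claim that for large $d$ the projection to $G(K)\backslash G(\mathbb A)$ is injective on $Y\cup Yg$.

Every point of $Y\cup Yg$ has a representative of height $O(d^3)$ whose $u'$-component is integral and fixes $x$ modulo $u'$. Suppose two such representatives differ by $\gamma\in G(K)$. Then $\mathrm{ht}(\gamma)=O(d^3)$ and $x\gamma\equiv x\pmod{u'}$. Let $f$ run over a fixed finite set of generators of the coordinate ring of the affine variety $X$. The function $f(x\gamma)-f(x)\in K$ has polar divisor of degree $O(d^3)$ and vanishes at a place of degree $d^4$. It is therefore zero. So $x\gamma=x$ and $\gamma\in H'(K)$, which proves the claim.

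**The matrix coefficient.** Let $\Psi_d$ be the normalized characteristic function of the image of $Y$. By the claim, with $dk$ the Haar probability measure,
$$\langle g\Psi_d,\Psi_d\rangle=\int_U\frac{\mathrm{vol}\{h\in\Omega:\ hkg\in Y\}}{\mathrm{vol}\,\Omega}\,dk .$$
The integrand vanishes unless $kg=h'k'$ with $h'\in H'(\mathbb A)$ and $k'\in U$. In that case $\mathrm{ht}(h')=\mathrm{ht}(g)$, and the integrand is the ratio (1) for $h'$. Finally, $kg\in H'(\mathbb A)U$ if and only if $xk_vg_v\in xU_v$ for all $v$. The set of such $k$ has measure $\prod_v\langle g_v\Phi_v,\Phi_v\rangle$. ∎

Decomposing $\Psi_d$ as in (R3) gives a probability measure $\mathbb P_d$, with expectation $\mathbb E_d$, on representations $\Pi$ with $\Pi^U\neq0$. For $v\ne u,u'$, let $s_v\in\check T/W$ be the Satake parameter of $\Pi_v$.

For a power $Q$ of $q$, let $\mathfrak m_Q$ be the spectral measure on $\check T/W$ of the normalized characteristic function of $X(\mathbb F_Q[[\varpi]])$. At a good place, $\Phi_v$ has spectral measure $\mathfrak m_{q_v}$.

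**Corollary 3.** *As $d\to\infty$:*

(a) *The law of $\Pi_u$ in the Bernstein variety converges weakly to the spectral measure of $\Phi_u$. For fixed good $v\neq v'$, the law of $(s_v,s_{v'})$ converges weakly to $\mathfrak m_{q_v}\otimes\mathfrak m_{q_{v'}}$.*

(b) *For fixed representations $V,V'$ of $\check G$, uniformly over good $v\ne v'$ of degree $\le d+1$,*
$$\mathbb E_d[\chi_V(s_v)\chi_{V'}(s_{v'})]=(1+o(1))\int\chi_V\,d\mathfrak m_{q_v}\int\chi_{V'}\,d\mathfrak m_{q_{v'}}.$$

*Proof.* (a) On $U$-fixed vectors, the Bernstein centre at $u$ and the spherical Hecke algebras act through compactly supported functions. Proposition 2 therefore gives convergence of moments. All the measures live on a fixed compact set, on which these algebras separate points and are closed under complex conjugation. Stone–Weierstrass gives weak convergence.

(b) By (R5), the relevant Hecke functions are nonnegative and supported in height $O(d)$. Integrate Proposition 2 against them. ∎

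## 4. Weights and monodromy

Let $\Sigma_e$ be the set of places of $K$ of degree $e$, and let $\mathrm{Av}_e$ denote the average over $v\in\Sigma_e$. Fix a geometric Frobenius element $\mathrm{Fr}\in W_F$; it has degree one.

**Proposition 4.** *Let $\Pi$ be as in (R3), with $\Pi^U\ne0$. There are a dominant $\xi\in X^*(T)_{\mathbb R}$, elements $t_v\in\check T_c$, a closed subgroup $S_\Pi\subset\check G_c\cap Z_{\check G}(\xi)$, and a tempered $\psi_\Pi$ with values in $Z_{\check G}(\xi)$, such that the following hold.*

(a) *$s_v=t_vq_v^{\xi}$ for all $v\ne u,u'$.*

(b) *$\varphi_{\Pi_u}(y)=\psi_\Pi(y,j(y))\|y\|^\xi$. Moreover $\psi_\Pi(I_F\times SU_2)\subset S_\Pi$, and $k_\Pi:=\psi_\Pi(\mathrm{Fr},1)$ lies in $\check G_c$.*

(c) *For every representation $V$ of $Z_{\check G}(\xi)$ and $e\in\{d,d+1\}$,*
$$\mathrm{Av}_e\,\chi_V(t_v)=\int_{S_\Pi}\chi_V(sk_\Pi^e)\,ds+O\bigl(\dim V\cdot d^4q^{-d/2}\bigr).$$
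*The implied constant depends only on $G$, $K$ and $U_u$.*

*Proof.* (a) Let $\sigma$ be a parameter of $\Pi$, and let $R'$ be the Zariski closure of its image. By (R4), each irreducible representation of $R'$ gives a sheaf that is pure of some weight $n$. The hyperbolic part of $\sigma(\mathrm{Fr}_v)$ acts on that representation by the scalar $q_v^{n/2}$. So this hyperbolic part is $q_v^\xi$, where $\xi\in\mathrm{Lie}\,R'$ is centralized by $R'$ and independent of $v$. Conjugate so that $\xi$ is dominant.

Put $\sigma^0=\sigma\cdot q^{-\xi\deg}$. It takes values in $Z_{\check G}(\xi)$ and is pure of weight $0$ in every representation. Take $t_v\in\check T_c$ conjugate in $Z_{\check G}(\xi)$ to the semisimple part of $\sigma^0(\mathrm{Fr}_v)$.

(b) Let $R$ be the Zariski closure of the image of $\sigma^0$, and $R^g$ that of the image of the geometric fundamental group. Both are reductive. The quotient $R/R^g$ is abelian and reductive, so it has no nontrivial unipotent elements.

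By Jacobson–Morozov, the Frobenius-semisimplified Weil–Deligne parameter of $\sigma^0$ at $u$ comes from a homomorphism $\psi_\Pi:W_F\times SL_2\to R$. The semisimplification of $\sigma^0|_{W_F}$ is then $\psi_\Pi(y,j(y))$, and (R3) gives the formula for $\varphi_{\Pi_u}$. By the description of $R/R^g$,
$$\psi_\Pi(I_F\times SL_2)\subset R^g,\qquad k_\Pi\equiv\sigma^0(\mathrm{Fr})\pmod{R^g}.$$
Purity of the monodromy filtration says that the eigenvalues of $k_\Pi$ have absolute value one. So $\psi_\Pi(W_F\times SU_2)$ lies in a maximal compact subgroup $R_c$ of $R$. Conjugating within $Z_{\check G}(\xi)$, we may assume $R_c\subset\check G_c$. Put $S_\Pi=R_c\cap R^g$. This is a maximal compact subgroup of the normal subgroup $R^g$.

(c) Consider the sheaf $V\circ\sigma^0$ on the curve with $u$ and $u'$ removed. It is tame at $u'$ by (R2). Only finitely many Bernstein components have $U_u$-fixed vectors, so by (R1) its Swan conductor at $u$ is $O(\dim V)$. The Grothendieck–Ogg–Shafarevich formula gives $\dim H^1_c=O(d^4\dim V)$.

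The trace of the $e$-th power of Frobenius on $H^2_c$ is
$$q^e\,\mathrm{tr}(k_\Pi^e\mid V^{R^g})=q^e\int_{S_\Pi}\chi_V(sk_\Pi^e)\,ds.$$
Its trace on $H^1_c$ is $O(d^4q^{e/2}\dim V)$, by (R4). All but $O(q^{e/2})$ of the $\mathbb F_{q^e}$-points of the curve have degree exactly $e$, and $e\,\#\Sigma_e=q^e+O(q^{e/2})$. The Lefschetz trace formula now gives (c). ∎

## 5. The unramified spectrum

**Proposition 5.** *There is a least majorant $\nu$. For all large $Q$, the measure $\mathfrak m_Q$ is supported on the image of $\check T_cQ^\nu$. For dominant $\lambda$,*
$$\lim_{Q\to\infty}Q^{-\langle\lambda,\nu\rangle}\int\chi_\lambda\,d\mathfrak m_Q=m(\lambda). \tag{2}$$
*Moreover $m(\kappa)=1$.*

*Proof.* **The real part is constant.** For $s=tQ^\xi$ with $t\in\check T_c$ and $\xi$ dominant, call $\xi$ the real part of $s$. It is a continuous function on $\check T/W$.

Fix good places $v\ne v'$. By Proposition 4(a), $s_v$ and $s_{v'}$ have the same real part $\mathbb P_d$-almost surely. By Corollary 3(a), the same holds for $\mathfrak m_{q_v}\otimes\mathfrak m_{q_{v'}}$. Independent random variables that are almost surely equal are constant. So there is a single dominant $\nu$ such that $\mathfrak m_{q_v}$ is supported on $\check T_cq_v^\nu$ for every good $v$. There are good places of every large degree.

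**Unitarity.** A point $tQ^\nu$ of the support belongs to a unitary representation, which is Hermitian. So some $w\in W$ satisfies $wt=t$ and $w\nu=-\nu$. This $w$ negates the character $\kappa/2$, and therefore $\kappa(t)=1$.

**The moments.** Put $E=\mathbb F_Q((\varpi))$, with ring of integers $\mathfrak o$. Since $X(\mathfrak o)$ is a single $G(\mathfrak o)$-orbit, the Cartan decomposition of $H(E)$ and (R5) give
$$\int\chi_\lambda\,d\mathfrak m_Q=\sum_{h\in H(E)/H(\mathfrak o)}h_\lambda(h)=\sum_{\mu:\ \mu^+\le\lambda}Q^{\delta(\mu)}\,\mathsf K_{\lambda\mu^+}(Q^{-1})\,\bigl(1+O(Q^{-1})\bigr). \tag{3}$$
This is a finite sum of nonnegative terms, and the left side is at most $Q^{\langle\lambda,\nu\rangle}\dim V_\lambda$. Taking $\lambda=\mu^+$ shows that $\delta(\mu)\le\langle\mu^+,\nu\rangle$. Thus $\nu$ is a majorant. The terms of (3) with $\mu^+<\lambda$ are then $O(Q^{\langle\lambda,\nu\rangle-1})$, which proves (2).

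The top $\nu$-eigenspace of $V_\lambda$ is $V_\lambda^M$. Hence, uniformly in $t\in\check T_c$,
$$Q^{-\langle\lambda,\nu\rangle}\chi_\lambda(tQ^\xi)=\chi^M_\lambda(t)+o(1)\quad\text{if }Q\to\infty\text{ and }(\xi-\nu)\log Q\to0. \tag{4}$$
Take $\lambda=\kappa$ and $\xi=\nu$. Since $\kappa(t)=1$ on the support, (2) gives $m(\kappa)=1$.

**Minimality.** Fix a dominant $\lambda$, and define a vector $c(s)$ by
$$c_i(s)=Q^{-i\langle\lambda,\nu\rangle}\,\mathrm{tr}(s\mid\Lambda^iV_\lambda),\qquad 1\le i\le\dim V_\lambda .$$
These are the elementary symmetric functions of the eigenvalues of $Q^{-\langle\lambda,\nu\rangle}s$ on $V_\lambda$. The largest modulus $\mathrm{rad}(c)$ of these eigenvalues is a continuous function of $c$. If $s$ has real part $\xi$, then
$$\mathrm{rad}(c(s))=Q^{\langle\lambda,\xi-\nu\rangle}. \tag{5}$$
So under $\mathfrak m_Q$ the vector $c$ lies in the compact set $Z=\{\mathrm{rad}=1\}$, which does not contain $0$.

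Let $\nu'$ be any majorant. By (3), $\int\chi_{\lambda'}\,d\mathfrak m_Q=O(Q^{\langle\lambda',\nu'\rangle})$ for each dominant $\lambda'$. Apply this to the constituents of $\Lambda^iV_\lambda\otimes\Lambda^iV_\lambda^*$. Since $-\nu'\in W\nu'$, we get
$$\int|c_i|^2\,d\mathfrak m_Q=O\bigl(Q^{2i\langle\lambda,\nu'-\nu\rangle}\bigr).$$
These integrals cannot all tend to zero, so $\langle\lambda,\nu'\rangle\ge\langle\lambda,\nu\rangle$. ∎

In particular, $\nu$ does not depend on $K$, $x$ or $U_u$.

## 6. Proof of Theorem B

**Step 1. Under $\mathbb P_d$, the quantity $d\,(\xi-\nu)$ tends to $0$ in probability.**

Fix a dominant $\lambda$. Choose $v\in\Sigma_d$ and put $Q=q^d$. By unitarity, each monomial in the $c_i(s_v)$ and their complex conjugates is a power of $Q$ times the character of a fixed representation of $\check G$. Its integral against $\mathfrak m_Q$ is bounded, because $c\in Z$ there. By Corollary 3(b), each mixed moment of $c$ under $\mathbb P_d$ differs by $o(1)$ from the same moment under $\mathfrak m_Q$.

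Every subsequence has a further subsequence along which the laws of $c$ under $\mathfrak m_Q$ converge to a measure on $Z$. A compactly supported measure is determined by its moments, so the laws under $\mathbb P_d$ converge to the same measure. Hence $\mathrm{rad}(c(s_v))\to1$ in probability. By (5), $d\,\langle\lambda,\xi-\nu\rangle\to0$ in probability. Now let $\lambda$ run over a finite spanning set.

**Step 2. For dominant $\lambda$ and $e\in\{d,d+1\}$, the variable**
$$A_{\lambda,e}=q^{-e\langle\lambda,\nu\rangle}\,\mathrm{Av}_e\,\chi_\lambda(s_v)$$
**tends to $m(\lambda)$ in probability.**

By Corollary 3(b) and (2), $\mathbb E_dA_{\lambda,e}\to m(\lambda)$. Expand $\mathbb E_d|A_{\lambda,e}|^2$ as an average over pairs $(v,v')$. By the same results, the terms with $v\ne v'$ tend uniformly to $m(\lambda)^2$. The terms with $v=v'$ are bounded, and they form a proportion $1/\#\Sigma_e$ of all terms. So the variance tends to zero.

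**Step 3. Passing to a limit group.**

Let $b$ be a point in the support of the spectral measure of $\Phi_u$. By Corollary 3(a), each neighbourhood of $b$ has $\mathbb P_d$-probability bounded below for large $d$. Steps 1 and 2 concern countably many random variables. A diagonal argument therefore gives a sequence $d\to\infty$ and representations $\Pi_d$, with real parts $\xi_d$, such that
$$\Pi_{d,u}\to b,\qquad d\,(\xi_d-\nu)\to0,\qquad A_{\lambda,e}(\Pi_d)\to m(\lambda)$$
for all dominant $\lambda$ and both values of $e$.

For large $d$ we have $Z_{\check G}(\xi_d)\subset\check M$, so Proposition 4(c) applies to $V^M_\lambda$. Write $S_d,\psi_d,k_d$ for the data attached to $\Pi_d$. Using (4), we obtain
$$\int_{S_d}\chi^M_\lambda(sk_d^e)\,ds\to m(\lambda)\qquad(e=d,\ d+1).$$
By Lemma 1 we may pass to a subsequence with $S_d\to S$, $\psi_d\to\psi$, $k_d\to k$ and $k_d^d\to a$. Then
$$\varphi_b(y)=\psi(y,j(y))\|y\|^\nu,\qquad \psi(I_F\times SU_2)\subset S,\qquad \psi(\mathrm{Fr},1)=k,$$
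and for all dominant $\lambda$,
$$\int_S\chi_\lambda^M(sa)\,ds=\int_S\chi^M_\lambda(sak)\,ds=m(\lambda). \tag{6}$$

**Step 4. The elements $a$ and $k$ lie in $S$.**

Since $m(\kappa)=1$, equation (6) forces $\kappa=1$ on $Sa$. Twisting by powers of $\kappa$ shows that *every* irreducible character of $\check M_c$ has nonnegative integral over $Sa$.

Let $f\ge0$ be a nonzero continuous class function on $\check M_c$ supported near $1$, and put $f^*(g)=f(g^{-1})$. The character expansion of $f*f^*$ converges absolutely. Its coefficients are nonnegative and its constant term is positive. So $f*f^*$ has positive integral over $Sa$. Shrinking the support of $f$ gives $1\in Sa$.

The same argument gives $1\in Sak$. Hence $a,k\in S$. It follows that $\psi(W_F\times SU_2)\subset S$ and $\kappa|_S=1$, and (6) becomes $\dim(V_\lambda^M)^S=m(\lambda)$.

**Step 5. Conclusion.**

Let $\mathcal C$ be the set of points of the Bernstein variety that satisfy the conclusion of Theorem B. It is closed, by Lemma 1. We have shown that it supports the spectral measure of each $\Phi_u$. As the orbit and $U_u$ vary, the translates of these vectors span $C_c^\infty(X(F))$. So almost every representation in the Plancherel decomposition maps into $\mathcal C$. The map from the unitary dual to the Bernstein variety is continuous [Td], so the whole support maps into $\mathcal C$. ∎

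## 7. Proof of Theorem A(1)

Now let $q$ be odd and $H=(G^\theta)^0$. We compute $\nu$ and $m(\lambda)$, and compare them with $\check G_X$.

### 7.1 Reduction to root data

The group $T=Z_G(T_H)$ is a split maximal torus, and $X_*(T_H)=X_*(T)^\theta$. View $2\rho_H$ as a $\theta$-fixed element of $X^*(T)_{\mathbb R}$. Define the positive roots of $G$ by a regular $\theta$-fixed vector close to $2\rho_H$. Then $\theta$ preserves the positive roots, $2\rho_H$ is dominant, and every $\theta$-fixed dominant cocharacter is $H$-dominant.

Simple root vectors can be chosen so that $\theta$ permutes them up to sign. The same formulas define an involution over $\mathbb Z[1/2]$, and hence a complex symmetric pair with the same tori and roots. By $\check G_X$ and $\iota_X$ we mean the objects attached to this complex pair. The rest of the section takes place over $\mathbb C$.

### 7.2 The dual group

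Let $A$ be a maximal torus among those on which $\theta$ acts by inversion. Let $T_1\supset A$ be a $\theta$-stable maximal torus, let $L=Z_G(A)$, and put $\mathfrak a^*=X^*(T_1)_{\mathbb R}^{-\theta}$. The little Weyl group $W_X$ is the image of $W(G,T_1)^\theta$ in $GL(\mathfrak a^*)$. We use the following properties of the construction in [KS].

- The group $\check G_X$ is connected and reductive. It has a maximal torus $\check A\subset\check T_1$ with $X_*(\check A)_{\mathbb R}=\mathfrak a^*$, and its Weyl group is $W_X$.
- Its coroots are primitive vectors in the root lattice of $G$.
- It commutes with $\iota_X$, which is a principal $SL_2$ of $\check L$. In particular $\iota_X(j(y))=\|y\|^{\rho_L}$.

Let $M_1\subset G$ be the Levi subgroup whose roots are those orthogonal to $\rho_L$. Then $\check G_X\subset\check M_1$. No root of $M_1$ is trivial on $A$. So a generic cocharacter of $A$ defines a basis of the roots of $M_1$, and $\vartheta=-\theta$ permutes this basis.

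Every element of $W(G,T_1)^\theta$ can be modified by $W_L$ so as to fix $\rho_L$. Hence $W_X=W_{M_1}^\vartheta$. It follows that the sums $\sum_{\alpha\in O}\alpha$, over the $\vartheta$-orbits $O$ of simple roots of $M_1$, are simple coroots of $\check G_X$. The corresponding root vectors are determined as follows.

- If $O=\{\alpha\}$, the root vector lies in the root space of $\check\alpha$.
- If $O=\{\alpha,\alpha'\}$ with $\alpha\perp\alpha'$, it lies in the sum of the root spaces of $\check\alpha$ and $\check\alpha'$. Both components are nonzero, because the coroot is $\alpha+\alpha'$.
- If $\alpha$ and $\alpha'$ are adjacent, then $\langle\check\alpha,\alpha+\alpha'\rangle=1$. The root is then $2\check\alpha|_{\check A}$, and the vector lies in the root space of $\check\alpha+\check\alpha'$.

Conjugation by $\check T_1$ normalizes the coefficients. So $\mathrm{Lie}\,\check G_X$ is the direct sum of the $\vartheta$-fixed part of the centre of $\mathrm{Lie}\,\check M_1$ and one subalgebra for each $\vartheta$-orbit of simple factors. The possibilities are listed below. The last column gives the highest weights of the representations with nonzero invariants. The invariants are always one-dimensional [Kr].

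| Type | Action of $\vartheta$ | Subalgebra | Highest weights |
|---|---|---|---|
| a | trivial | the whole factor | $0$ |
| b | swaps two factors | twisted diagonal | $\lambda=-w_0\vartheta\lambda$ |
| c | flips $A_{2r-1}$ | $\mathfrak{sp}_{2r}$ | sums of $\omega_2,\omega_4,\dots,\omega_{2r-2}$ |
| d | flips $A_{2r}$ | $\mathfrak{sp}_{2r}$ | all |
| e | flips $D_{r+1}$ | $\mathfrak{so}_{2r+1}$ | multiples of $(1,0,\dots,0)$ |
| f | flips $E_6$ | $\mathfrak f_4$ | sums of $\omega_1,\omega_6$ |

Here $w_0$ is the longest element of $W_{M_1}$. Extend the positive roots of $M_1$ to $G$ so that $\rho_L$ is dominant. This positive system is preserved by $w_0\theta$. Use it to identify the based root datum of $T_1$ with that of $T$. In the coordinates of §7.1 we then have $\vartheta=-w_0\theta$.

### 7.3 The vector $2\rho_H-\rho$

Put $\eta=2\rho_H-\rho$, let $\nu'$ be the dominant conjugate of $\rho_L$, and put $\beta=\nu'-\eta$. The decomposition $\eta=\nu'-\beta$ is the one in Vogan's lowest $K$-type algorithm [Vo], applied to the trivial $K$-type. We verify what we need directly.

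**Lemma 6.** *The vector $\beta$ is a nonnegative combination of simple roots of $M_1$. The irreducible representation of $\check M_1$ of highest weight $\lambda$ has one-dimensional $\check G_X$-invariants if*
$$\theta\lambda=\lambda\quad\text{and}\quad\langle\lambda,\beta\rangle=0, \tag{7}$$
*and has no invariants otherwise.*

*Proof.* The statement depends only on Lie algebras and is compatible with products. On the centre of $M_1$ we have $\vartheta=-\theta$, so there the condition for invariants is $\theta\lambda=\lambda$. If $\theta$ is trivial on a simple factor of $G$, then on that factor $\eta=\nu'=\rho$ and $M_1$ is a torus. If $\theta$ swaps two simple factors, then on them $\eta=\nu'=0$ and the type is b. It remains to go through Cartan's list, up to automorphisms.

For the classical pairs we use standard coordinates. The vector $2\rho_H$ is found by sorting coordinates into dominant position. Exponents denote repetition, and a bracketed entry is present only when $n$ is odd. In rows involving $n$ we put $s=\lfloor n/2\rfloor$.

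| $G,\ H$ | $\eta$ | $\nu'$ | $[L,L]$ | Type |
|---|---|---|---|---|
| $GL_n,\ SO_n$ | $((-\frac12)^s,[0],(\frac12)^s)$ | $0$ | $1$ | a |
| $GL_{2r},\ Sp_{2r}$ | $((\frac12)^r,(-\frac12)^r)$ | $\eta$ | $SL_2^r$ | b |
| $GL_{2r+k},\ GL_r\times GL_{r+k}$, $k$ even | $(\frac{k-1}2,..,\frac12,(-\frac12,\frac12)^r,-\frac12,..,\frac{1-k}2)$ | $(\frac{k-1}2,..,\frac12,0^{2r},-\frac12,..,\frac{1-k}2)$ | $SL_k$ | c |
| same, $k$ odd | $(\frac{k-1}2,..,1,0^{2r+1},-1,..,\frac{1-k}2)$ | $\eta$ | $SL_k$ | d |
| $SO_{2n+k},\ SO_n\times SO_{n+k}$, $k$ odd | $(\frac k2-1,..,\frac12,(-\frac12)^n)$ | $(\frac k2-1,..,\frac12,0^n)$ | $SO_k$ | a |
| same, $k>0$ even | $(\frac k2-1,..,0,(-1,0)^s,[0])$ | $(\frac k2-1,..,0,0^n)$ | $[SO_k,SO_k]$ | e |
| same, $k=0$ | $((-1,0)^s,[0])$ | $0$ | $1$ | a |
| $Sp_{2n},\ GL_n$ | $((-1,0)^s,[-1])$ | $0$ | $1$ | a |
| $Sp_{4r+2k},\ Sp_{2r}\times Sp_{2r+2k}$ | $(k,..,1,(0,1)^r)$ | $(k,..,1,(\frac12)^{2r})$ | $SL_2^r\times Sp_{2k}$ | c |
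| $SO_{2n},\ GL_n$ | $((0,1)^s,[0])$ | $((\frac12)^{2s},[0])$ | $SL_2^s$ | c |

For the exceptional pairs we use Bourbaki's numbering. We list $2\rho_H$ by its coordinates in the fundamental weights, so subtracting $1$ from each digit gives $\eta$. In the equal-rank rows, the simple roots labelled $2$ are exactly those that are roots of $H$. This determines $\theta$ and allows each row to be checked. Tuples in the $\beta$ column are coefficients of simple roots, and $\beta_0=\alpha_2+\alpha_3+\alpha_4+\alpha_5$.

| $G,\ H$ | $2\rho_H$ | $\nu'$ | $\beta$ | $[L,L]$ | Type |
|---|---|---|---|---|---|
| $G_2,\ A_1A_1$ | 20 | $0$ | $(1,1)$ | $1$ | a |
| $F_4,\ C_3A_1$ | 1102 | $0$ | $(1,2,3,1)$ | $1$ | a |
| $F_4,\ B_4$ | 2202 | $\omega_1+\frac12(\omega_2+\omega_4)$ | $\frac12\alpha_3$ | $B_3$ | a |
| $E_6,\ C_4$ | 121011 | $0$ | $(1,1,2,3,2,1)$ | $1$ | a |
| $E_6,\ A_5A_1$ | 200202 | $0$ | $\beta_0$ | $1$ | f |
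| $E_6,\ D_5\mathbb G_m$ | 220202 | $\omega_2+\frac12(\omega_1+\omega_6)$ | $\frac12(\alpha_3+\alpha_5)$ | $A_3$ | c |
| $E_6,\ F_4$ | 121211 | $\omega_2+\omega_4$ | $0$ | $D_4$ | b |
| $E_7,\ A_7$ | 2002020 | $0$ | $\frac12(2,5,6,8,7,4,3)$ | $1$ | a |
| $E_7,\ D_6A_1$ | 2002022 | $\omega_7$ | $\beta_0$ | $(3A_1)''$ | f |
| $E_7,\ E_6\mathbb G_m$ | 2022020 | $\omega_1+\omega_3$ | $\frac12(\alpha_2+\alpha_5+\alpha_7)$ | $D_4$ | c |
| $E_8,\ D_8$ | 20020202 | $0$ | $(2,4,5,7,6,4,3,1)$ | $1$ | a |
| $E_8,\ E_7A_1$ | 20020222 | $\omega_7+\omega_8$ | $\beta_0$ | $D_4$ | f |

In each row the type is read off from $\vartheta=-w_0\theta$, and $\beta$ is a nonnegative combination of simple roots of $M_1$. Its support is as follows.

- In type a, it consists of all simple roots of $M_1$.
- In types b and d, it is empty.
- In type c, it consists of the odd-numbered nodes of $A_{2r-1}$.
- In type e with $r\ge2$, it consists of all nodes of $D_{r+1}$ except the first. For $r=1$ it is empty, and $\theta$ negates the last coordinate.
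- In type f, it is $\{\alpha_2,\alpha_3,\alpha_4,\alpha_5\}$.

In types c, d and f, $\theta$ acts trivially on $T$. In every case, (7) is the condition in the last column of the table in §7.2. ∎

### 7.4 Identification of $S$

Since $2\rho_H$ is dominant, every $H$-dominant $\mu$ satisfies
$$\delta(\mu)\le\langle\mu^+,\eta\rangle=\langle\mu^+,\nu'\rangle-\langle\mu^+,\beta\rangle\le\langle\mu^+,\nu'\rangle. \tag{8}$$
The first inequality is an equality exactly when $\mu\in\mathrm{Stab}_W(2\rho_H)\,\mu^+$. Also $-\rho_L$ is conjugate to $\rho_L$, so $\nu'$ is a majorant.

Choose a rational inner product invariant under $W$ and $\theta$. Minimality of $\nu$ gives $(\nu,\nu)\le(\nu,\nu')$. Next, apply $\delta(\mu)\le\langle\mu^+,\nu\rangle$ to a cocharacter $\mu$ that is a positive multiple of the $\theta$-fixed vector $\nu'$. Since $\beta\perp\nu'$, this gives $(\nu',\nu')\le(\nu',\nu)$. Adding the two inequalities yields $|\nu-\nu'|^2\le0$. Hence $\nu=\nu'$ and $\check M=\check M_1$.

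Suppose $\mu$ is counted by $m(\lambda)$. Then $\lambda=\mu^+$ is $\theta$-fixed, and (8) shows that $\langle\lambda,\beta\rangle=0$ and $\mu\in\mathrm{Stab}_W(2\rho_H)\lambda$. This stabilizer is generated by the reflections in the simple roots $\alpha$ with $\langle\check\alpha,\eta\rangle=-1$. Such a root has $\langle\check\alpha,\beta\rangle>0$. It therefore lies in the support of $\beta$, and so it is orthogonal to $\lambda$. Hence $\mu=\lambda$.

Conversely, if a dominant $\lambda$ satisfies (7), then $\mu=\lambda$ is counted. So $m(\lambda)=1$ if (7) holds, and $m(\lambda)=0$ otherwise. In particular $\kappa$ satisfies (7).

Let $S$ and $\psi$ be given by Theorem B, and let $S_{\mathbb C}$ be the Zariski closure of $S$. Twisting by powers of $\kappa$ and using Lemma 6, we find
$$\dim V^{S_{\mathbb C}}=\dim V^{\check G_X}\le1$$
for every irreducible representation $V$ of $\check M$. By (R7), an element of $\check M$ conjugates $S_{\mathbb C}$ to $\check G_X$. This element commutes with $\|y\|^\nu=\iota_X(j(y))$. Conjugating $\psi$ by it proves Theorem A(1). ∎

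## 8. Proof of Theorem A(2)

Let $\mathfrak s$ be the Bernstein component of $\pi$. By (R1), all parameters on $\mathfrak s$ factor through $W_F/I'$ for some open subgroup $I'\subset I_F$ normal in $W_F$. Choose generators $y_1,\dots,y_n$ of this quotient. Evaluating parameters at them gives a morphism $p:\mathfrak s\to\check G^n/\!/\check G$.

Put
$$R=\check G_X\cdot(2\nu)(\mathbb C^\times),\qquad D=\prod_i\check G_X\|y_i\|^\nu\subset R^n.$$
The group $R$ is reductive, and $D$ is closed and stable under $R$-conjugation. By (R6), the image $\overline D$ of $D$ in $\check G^n/\!/\check G$ is closed.

Let $f$ be a regular function vanishing on $\overline D$. Let $z$ be the element of the Bernstein centre equal to $f\circ p$ on $\mathfrak s$ and to zero on the other components. By Theorem A(1), $z$ vanishes on the support of $L^2(X(F))$, so it annihilates $C_c^\infty(X(F))$.

On functions invariant under a given compact open subgroup, $z$ acts by convolution with a compactly supported function. Every such invariant function is a locally finite sum of compactly supported invariant functions. So $z$ annihilates all smooth vectors in $C^\infty(X(F))$, and in particular it annihilates $\pi$. Since $f$ was arbitrary, $p(\pi)\in\overline D$.

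Choose a tuple in $D$ that maps to $p(\pi)$ and has closed $R$-orbit. By (R6) its $\check G$-orbit is also closed, so it is conjugate to $(\varphi_\pi(y_i))_i$. After this conjugation, $\varphi(y)=\varphi_\pi(y)\|y\|^{-\nu}$ is a homomorphism from $W_F$ to $\check G_X$. ∎
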